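\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{example}[thm]{Example}

\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\T{{\mathbb T}}
\def\Z{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\cC{{\mathcal C}}
\def\cE{{\mathcal E}}
\def\cI{{\mathcal I}}
\def\cL{{\mathcal L}}
\def\cW{{\mathcal W}}
\def\run{\R^{\rm un}}
\def\Icl{\cI_{\rm cl}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\sign}{sign}

\title[Entropy at complex temperature]{Entropy at complex temperature and the values of the $\Phi^4_3$ functional integral}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

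\begin{abstract}
We prove that the renormalized functional integral of the $\Phi^4$ theory on the three-dimensional torus, with an arbitrary source and a mass term of arbitrary sign, is for every $\hbar>0$ the Laplace transform of a distribution which is analytic outside the finitely many critical values of the classical action. The singularity due to a nondegenerate classical solution is given by the Borel transform of its loop expansion. If all solutions are nondegenerate, their loop expansions therefore determine the integral exactly. We deduce that the generating function belongs to an explicit ordered field $\run$ with a Frobenius flow, a Teichm\"uller lift and a tropical residue map. This proves, for this theory, a precise form of a conjecture of Connes. The main tool is an extension to complex $\hbar$ of the variational formula relating free energy and entropy.
\end{abstract}

\maketitle
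\tableofcontents

\section{Introduction}

This paper determines what kind of function of Planck's constant is produced by the functional integral of the $\Phi^4$ theory in dimension three. The question comes from the Witt construction in characteristic one of Connes \cite{C}, which recovers ordinary addition from the maximum by means of entropy:
\begin{equation}\label{entropy}
\log(e^x+e^y)=\max_{0\le\alpha\le1}\big(\alpha x+(1-\alpha)y-\alpha\log\alpha-(1-\alpha)\log(1-\alpha)\big).
\end{equation}
Applied to the tropical semi-field, the construction yields functions of a temperature $T$. The Teichm\"uller lifts are the exponentials $e^{-\xi/T}$, the Frobenius rescales $T$, and the residue of $f$ is $\lim_{T\to0}f(T)^T$. Connes conjectured that the field generated by these exponentials has an extension $\run$, analogous to the maximal unramified extension of $\Q_p$, which contains the Euclidean functional integrals with $T=\hbar$. He also proposed to approach these integrals through \eqref{entropy}. Connes and Consani \cite{CC} later built archimedean period rings out of Laplace transforms of measures. The problem is thus to write a functional integral as a superposition of Teichm\"uller lifts, with enough control that sums, products and quotients of such integrals keep a sign and a residue.

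We solve this problem for the action
\begin{equation}\label{action}
S(\phi)=\int_{\T^3}\Big(\tfrac12|\nabla\phi|^2+\tfrac12\phi^2+\tfrac14\phi^4+\tfrac12a\phi^2-J\phi\Big),
\end{equation}
where $a$ and $J$ are arbitrary smooth real functions. The action may have many critical points, and they may be degenerate. In dimension three Wick ordering no longer suffices: divergent mass and vacuum counterterms are needed \cite{GJ}, \cite{Fe}. We let $Z$ be the renormalized integral of $e^{-S/\hbar}$, and show in Theorem \ref{main} that
\begin{equation}\label{laplace}
Z=\int e^{-\xi/\hbar}\mu(\xi)\,d\xi\qquad\forall\,\hbar>0 .
\end{equation}
Here $\mu$ is a distribution whose support begins at $\min S$. It is real analytic outside the critical values of $S$, which form a finite set. On each side of a critical value it has a convergent expansion in fractional powers and logarithms.

In Theorem \ref{inst} we compute the singularities. Let $\varphi$ be a nondegenerate critical point of Morse index $\iota$, let $\sum c_m(\varphi)\hbar^m$ be its renormalized loop expansion, and put $\beta_\varphi(\sigma)=\sum c_m(\varphi)\sigma^m/m!$. This series converges near $0$, and $\varphi$ contributes to the primitive of $\mu$ the singular term
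\begin{equation}\label{singintro}
\beta_\varphi(\sigma)\,\Theta_\iota(\sigma),\qquad \sigma=\xi-S(\varphi),\qquad
\Theta_\iota(\sigma)=\re\Big[i^\iota\Big(1_{\sigma>0}+\frac i\pi\log|\sigma|\Big)\Big].
\end{equation}
When all critical points are nondegenerate, finitely many Feynman series thus determine $Z$ for all $\hbar>0$. We also obtain a criterion for Borel summability, the failure of summability for a double well, and the stationary phase formula for imaginary $\hbar$.

In finite dimension such statements are classical (see \cite{Ph}). In field theory they are the picture of 't~Hooft \cite{tH}, in which $\mu(\xi)$ is the ``volume'' of the level set $S=\xi$. This picture was developed heuristically for scalar theories in dimension less than four by Serone, Spada and Villadoro \cite{SSV}. On the rigorous side, Borel summability of the expansion around $\phi=0$ at weak coupling was proved in \cite{EMS} in dimension two and by Magnen and S\'en\'eor \cite{MS} in dimension three. The radius of convergence of its Borel transform was studied in \cite{MR}. In the presence of several classical solutions, the results that we know of in dimension three give the leading exponential rate (see \cite{KM}). In dimension two, an asymptotic expansion at the minima is proved in \cite{GST}. Such results do not see the classical solutions above the minimum.

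Our proof follows the suggestion of \cite{C} to start from entropy. For Gaussian integrals, \eqref{entropy} becomes the formula of Bou\'e and Dupuis \cite{BD}, which expresses $-\log Z$ as a minimal cost over random drifts. Barashkov and Gubinelli \cite{BG} used it to construct $\Phi^4_3$. That formula rests on positivity, whereas \eqref{laplace} requires complex values of $\hbar$. The argument has three steps.
\begin{itemize}
\item In \S\ref{entsect} we show that the half of the formula which bounds $|Z|$ from above survives for $|\arg\hbar|<3\pi/2$, with complex drifts. A variant bounds the jump of $Z$ across the negative axis. This is the main new ingredient.
\item In \S\ref{rensect} we compare the renormalized cost of a complex drift with its classical cost, uniformly in the cutoff. The form of the drift is adapted from \cite{BG}.
\item In \S\ref{lapsect} we integrate out the high frequencies. The result has an exponentially small jump, and hence a convergent Borel transform by the usual dispersion argument (see \cite{BW}, \cite{Ra}). This leaves an analytic integral in finitely many variables.
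\end{itemize}

In \S\ref{runsect} we show that the Laplace transforms of the type \eqref{laplace} generate a field with the structure expected of $\run$. Since \cite{C} describes $\run$ only by its properties, the definition is part of what we propose. One of those properties, a power series expansion of $f(T)^T$, turns out to be incompatible with the conjecture and has to be weakened. We work in finite volume and on the real $\xi$-axis throughout, and we do not address the arithmetic role of $\run$.

\section{The renormalized integral}

\subsection{Cutoff and counterterms}
Let $\T^3=(\R/2\pi\Z)^3$. An integral with no specified variable is taken over $\T^3$ for the Haar probability measure. Let $H$ be the real Sobolev space $H^1(\T^3)$ with $\langle\phi,\psi\rangle=\int(\nabla\phi\cdot\nabla\psi+\phi\psi)$. We extend this form \emph{bilinearly} to $H_\C$, and write $\|\cdot\|$ for the hermitian norm. Then
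\[
S(\phi)=\tfrac12\langle\phi,\phi\rangle+V(\phi),\qquad V(\phi)=\int\big(\tfrac14\phi^4+\tfrac12a\phi^2-J\phi\big).
\]
Let $\Pi_0$ be the projection on constants and, for $j\ge1$, let $\Pi_j$ be the projection on the frequencies $2^{j-1}\le|k|<2^j$. Put
\[
P_n=\sum_{j<n}\Pi_j,\qquad H_n=P_nH,\qquad G_j=\Pi_j(1-\Delta)^{-1}.
\]
One has
\begin{equation}\label{dual}
\int fu=\langle G_jf,u\rangle\qquad\forall\,u\in\Pi_jH_\C .
\end{equation}
Whenever a time $s\ge0$ occurs, $j$ denotes its integer part. Let $\Gamma_s$ be the convolution kernel of $\sum_{i<j}G_i+(s-j)G_j$, so that $\dot\Gamma_s$ is the kernel of $G_j$. Products of kernels are pointwise. We use the standard counterterms
\[
\gamma_s=6\int\Gamma_s^3,\qquad e_n=\frac34\int\Gamma_n^4,\qquad e'_n=\frac92\sum_k\widehat{\Gamma_n^2}(k)^3 .
\]
With $c=\hbar\Gamma_n(0)$, ${:}\phi^2{:}=\phi^2-c$ and ${:}\phi^4{:}=\phi^4-6c\phi^2+3c^2$, we set
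\[
V_n(\phi)=\int\Big(\tfrac14{:}\phi^4{:}+\tfrac12(a+\hbar^2\gamma_n){:}\phi^2{:}-J\phi\Big)+\hbar^3e_n-\hbar^4e_n' .
\]
We write $z=1/\hbar$. For $z>0$ the integral with cutoff is
\begin{equation}\label{Zn}
Z_n(z)=\Big(\frac z{2\pi}\Big)^{\frac12\dim H_n}\int_{H_n}e^{-z(\frac12\|\phi\|^2+V_n(\phi))}\,d\phi .
\end{equation}
The renormalized integral is $Z=\lim Z_n$. The existence of the limit will be recovered in Proposition \ref{limit}.

\subsection{Complex values of $\hbar$}
Let $z=|z|e^{i\theta}$ be a point of the Riemann surface of the logarithm with $|\theta|<3\pi/2$, and put $\omega=e^{-i\theta/3}$. Then
\begin{equation}\label{omega}
\re(z\omega^2)=\re(z\omega^4)=|z|\cos(\theta/3)>0 .
\end{equation}
For $0\le s\le n$ let $D_s$ be the positive square root of $P_n-P_j-(s-j)\Pi_j$. For $\phi\in H_{n,\C}$ define
\[
F(s,\phi)=\Big(\frac{z\omega^2}{2\pi}\Big)^{\frac12\dim H_n}\int_{H_n}e^{-\frac12z\omega^2\|y\|^2-zV_n(\phi+\omega D_sy)}\,dy .
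\]
We denote by $\nabla_j$ and $\Delta_j$ the holomorphic gradient and Laplacian along the Euclidean space $\Pi_jH$.

\begin{lem}\label{heatlem}
The function $F$ is continuous, it is holomorphic in $(z,\phi)$, and
\begin{equation}\label{heat}
\partial_sF+\tfrac12\hbar\,\Delta_jF=0,\qquad F(n,\phi)=e^{-zV_n(\phi)} .
\end{equation}
There are $c,C>0$, depending on $n$ and $z$, such that for $y\in H_n$ and $\psi\in H_{n,\C}$
\begin{equation}\label{crude}
\begin{gathered}
\re\big(zV_n(\psi+\omega y)\big)\ge c\|y\|^4-C(1+\|\psi\|^4),\\
\log|F(s,\psi+\omega y)|\le C(1+\|\psi\|^4).
\end{gathered}
\end{equation}
\end{lem}
\proof
The first bound follows from \eqref{omega} and Young's inequality, and it implies the second. If $\omega$ is regarded as an independent complex variable, the integral is holomorphic in $(z,\omega,\phi)$ as long as $z\omega^2$ and $z\omega^4$ have positive real parts. By scaling it does not depend on $|\omega|$, so it is locally independent of $\omega$. This gives the holomorphy in $z$. Equation \eqref{heat} follows by integration by parts in $y$.
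\endproof

For an integer $0\le j_0\le n$ and $x\in H_{j_0,\C}$ we put
\[
Z_n(x,z)=e^{-\frac12z\langle x,x\rangle}F(j_0,x).
\]
This is the integral over the high frequencies when the low ones are fixed at $x$. For $j_0=0$ it is the analytic continuation of $Z_n(z)$. For $z>0$ one has
\begin{equation}\label{fubini}
Z_n(z)=\Big(\frac z{2\pi}\Big)^{\frac12\dim H_{j_0}}\int_{H_{j_0}}Z_n(x,z)\,dx .
\end{equation}

\section{Entropy at complex temperature}\label{entsect}

\subsection{Controls}
Let $W_s$ be the continuous Gaussian process with independent increments whose covariance kernel at time $s$ is $\Gamma_s$. During $[j,j+1]$ it moves as a standard Brownian motion of $\Pi_jH$. Its Wick powers $W_s^{(m)}$ are martingales. We put
\[
\dot Y_s=-G_jW_s^{(3)},\qquad Y_s=\int_0^s\dot Y_r\,dr .
\]
Fix $j_0\le n$, a square root $t$ of $\hbar$ and a background field $\varphi\in H_{n,\C}$, and let $x=P_{j_0}\varphi$. A \emph{control} is a progressively measurable process $\ell_s\in\Pi_jH_\C$, $j_0\le s\le n$. We set
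\[
v=\int_{j_0}^n\ell_s\,ds,\qquad \cE=\int_{j_0}^n\|\ell_s\|^2ds+\|v\|_{L^4}^4,
\]
and call $\ell$ \emph{admissible} if $\E\,\cE<\infty$. The spaces $\Pi_jH$ are orthogonal, so $\|v\|^2\le\int\|\ell_s\|^2ds$. A control drives the field
\begin{equation}\label{drive}
\phi_s=tW_s+\zeta_s,\qquad \zeta_s=x-tW_{j_0}+\int_{j_0}^su_r\,dr,\qquad u_s=\ell_s+\vartheta_s,
\end{equation}
where
\begin{equation}\label{theta}
\vartheta_s=\Pi_j\varphi+t^3\dot Y_s-t^2\bar q_s,\qquad q_s=3G_j\big(W_s^{(2)}\zeta_j\big).
\end{equation}
Here $\bar q_s$ is the radial retraction of $q_s$ on the ball of radius $2^{j/8}$ of $H_\C$. Since $\zeta_j$ is known at time $j$, these equations define $\zeta$ successively on the intervals $[j,j+1]$. Note that $\phi_{j_0}=x$. The \emph{cost} of an admissible control is the complex number
\[
\cI_n(\ell)=\E\Big[\tfrac12\langle x,x\rangle+\tfrac12\int_{j_0}^n\langle u_s,u_s\rangle\,ds+V_n(\phi_n)\Big].
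\]
The choice of $\vartheta$ will matter only in \S\ref{rensect}. For now we need only the following consequence of the retraction:
\begin{equation}\label{polyb}
\sup_s\|\vartheta_s\|\ \text{ is bounded by a polynomial in }\sup_{s\le n}\|W_s\|,\text{ whatever the control.}
\end{equation}

\subsection{The variational inequality}

\begin{thm}\label{var}
$(1)$ Let $|\theta|<3\pi/2$ and $Z_n(x,z)\ne0$. There is an admissible control with values in $\omega H$ such that
\[
\log|Z_n(x,z)|\le-\re\big(z\,\cI_n(\ell)\big).
\]
$(2)$ Let $z<0$, $z_\pm=|z|e^{\pm i\pi}$ and $Z_n(x,z_+)\neq Z_n(x,z_-)$. There is an admissible control such that
\[
\log|Z_n(x,z_+)-Z_n(x,z_-)|\le\log2-\re\big(z\,\cI_n(\ell)\big).
\]
It takes values in $iH$ up to a stopping time $\tau$ with $\int_{j_0}^\tau\|\ell_s\|^2ds=1$. After $\tau$ it stays in one of the two spaces $e^{\mp i\pi/3}H$, chosen at time $\tau$.

\noindent$(3)$ Let $z>0$ and let $\varphi$ be real. Then $\log Z_n(x,z)\ge-z\,\cI_n(\ell)$ for every real admissible control.
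\end{thm}
\proof
$(1)$ Let $g_s=\hbar\,\nabla_jF(s,\phi_s)/F(s,\phi_s)$. Using $H_\C=\omega H\oplus i\omega H$, we define the control by
\begin{equation}\label{feedback}
g_s-\vartheta_s=\ell_s+\ell_s^\perp,\qquad \ell_s\in\omega H,\quad\ell_s^\perp\in i\omega H .
\end{equation}
For each path of $W$, this turns \eqref{drive} into an ordinary differential equation which is locally Lipschitz where $F\neq0$. It has a unique adapted solution as long as $\phi_s$ and $1/F(s,\phi_s)$ stay bounded. By It\^o's formula and \eqref{heat},
\[
d\log F(s,\phi_s)=t^{-1}\langle g_s,dW_s\rangle+z\big(\langle g_s,u_s\rangle-\tfrac12\langle g_s,g_s\rangle\big)ds .
\]
Since $g_s-u_s=\ell^\perp_s$ and $\langle\ell^\perp_s,\ell^\perp_s\rangle=-\omega^2\|\ell^\perp_s\|^2$, this gives
\begin{equation}\label{ito}
d\log|F|=\re\big(t^{-1}\langle g_s,dW_s\rangle\big)+\tfrac12\Big(\re\big(z\langle u_s,u_s\rangle\big)+\re(z\omega^2)\|\ell_s^\perp\|^2\Big)ds .
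\end{equation}
Now $\re(z\langle\ell_s,\ell_s\rangle)=\re(z\omega^2)\|\ell_s\|^2$. So the coefficient of $ds$ lies between $c\|g_s\|^2-C\|\vartheta_s\|^2$ and $C(\|g_s\|^2+\|\vartheta_s\|^2)$, with $c>0$.

As $\int^s\ell_r\,dr\in\omega H$, it follows from \eqref{crude} and \eqref{polyb} that $\log|F(s,\phi_s)|$ is bounded above, for all $s$, by one integrable random variable. Stop \eqref{ito} when $\|\phi_s\|+1/|F|$ exceeds $m$, take expectations and let $m\to\infty$. This shows that $\E\int\|g_s\|^2ds<\infty$, the integral being taken over the lifetime of the solution. Hence the martingale in \eqref{ito} is bounded in $L^2$, and both $\phi_s$ and $\log|F(s,\phi_s)|$ stay bounded almost surely. The solution therefore exists up to time $n$, and $\E\int\|\ell_s\|^2ds<\infty$.

We now take the expectation of \eqref{ito} and drop the term in $\ell^\perp$:
\[
\log|F(j_0,x)|\le-\E\,\re\Big(zV_n(\phi_n)+\tfrac12z\int_{j_0}^n\langle u_s,u_s\rangle\,ds\Big).
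\]
The variable $\re(zV_n(\phi_n))=-\log|F(n,\phi_n)|$ is integrable. By \eqref{crude} this forces $\E\|v\|^4<\infty$, so $\ell$ is admissible.

$(2)$ Let $F_\pm$ be the functions attached to $z_\pm$. They solve the same equation \eqref{heat} with the same final value. Thus $F_+-F_-$ solves the heat equation and vanishes at time $n$. Apply \eqref{feedback} to $F_+-F_-$, with $i$ in place of $\omega$; note that $zi^2=|z|>0$. Stop at the time $\tau$ when $\int\|\ell_s\|^2ds$ reaches $1$, or at $\tau=n$ if this does not happen.

Before $\tau$ one has $\|\int^s\ell_r\,dr\|\le1$, so $\log|F_+-F_-|$ again has an integrable upper bound. The argument of $(1)$ shows that the solution exists up to $\tau$ and that $\log|F_+-F_-|(\tau,\phi_\tau)$ is integrable. In particular $\tau<n$ almost surely. Choose at time $\tau$ the sign for which $|F_\pm(\tau,\phi_\tau)|$ is the larger, so that
\[
\log|F_+-F_-|(\tau,\phi_\tau)\le\log2+\log|F_\pm(\tau,\phi_\tau)| .
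\]
On each of the two resulting events, continue from $\tau$ as in $(1)$, using $F_\pm$ and $\omega=e^{\mp i\pi/3}$. Adding the inequalities for the two stages gives the result.

$(3)$ This is the easy half of the formula of \cite{BD}. The law of a Brownian motion with added drift $u/t$ has entropy at most $\frac z2\E\int\|u_s\|^2ds$ relative to Wiener measure (\cite{Le}, Proposition 1). One concludes by Gibbs' inequality, which is the general form of \eqref{entropy}.
\endproof

\section{Renormalization}\label{rensect}

\subsection{Gaussian estimates}
We write $[k]=(1+|k|^2)^{1/2}$ and $\cC^\alpha=B^\alpha_{\infty,\infty}(\T^3)$. For a family of random variables, $X\lesssim\lambda$ means that $X/\lambda$ is bounded in $L^p$ for each $p<\infty$. For $s\le n$ we introduce the function and the operator
\[
X_s=\dot\gamma_sW_n+3P_j\big(W_s^{(2)}\dot Y_s\big),\qquad
U_s=\dot\gamma_s-9P_jW_s^{(2)}G_jW_s^{(2)}P_j .
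\]
In $U_s$ the Wick squares act by multiplication.

\begin{lem}\label{gauss}
There is $\kappa>0$ such that for every $\varepsilon>0$, uniformly in $s\le n$ and in the integers $m\le n$:

\noindent$a)$ $\|W_s^{(2)}\|_{L^\infty}\lesssim2^{(1+\varepsilon)j}$ and $\|\dot Y_s\|_{\cC^{2/5}}\lesssim2^{-\kappa j}$;

\noindent$b)$ $\|W_nY_n^i-W_mY_m^i\|_{\cC^{-5/8}}\lesssim2^{-\kappa m}$ for $i=0,1,2,3$;

\noindent$c)$ $\|X_s\|_{H^{-3/4}}+\|U_s\|_{H^{1/4}\to H^{-1/4}}\lesssim2^{-\kappa j}$, and $\dot\gamma_s$ is bounded.
\end{lem}
\proof
The fields below are stationary, and are polynomials of bounded degree in Gaussian variables. For such a field $D$, the second moment of $(1-\Delta)^{\alpha/2}D$ at any point is $\E\|D\|^2_{H^\alpha}$. Hypercontractivity \cite{Ja} and the Sobolev embedding give
\begin{equation}\label{hyper}
\E\|D\|_{H^\alpha}^2\le\lambda^2\ \Longrightarrow\ \|D\|_{H^\alpha}+\|D\|_{\cC^{\alpha-\varepsilon}}\lesssim\lambda .
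\end{equation}
One has $0\le\widehat\Gamma_s(k)\le[k]^{-2}1_{|k|\le2^j}$, hence $\Gamma_s(0)\le C2^j$. By convolution, for $p\ge3$ and $c\ge0$,
\begin{equation}\label{kernels}
\widehat{\Gamma_s^2}(k)\le C[k]^{-1},\qquad\widehat{\Gamma_s^p}(k)\le C(j+1)2^{(p-3)j},\qquad\widehat{\dot\Gamma_s\Gamma_s^c}(k)\le C2^{(c-2)j}.
\end{equation}
Let $\mathbf e_k$ be the characters of $\T^3$. Expand $\int\mathbf e_{-k}W_s^{(p)}G_j(W_s^{(p')}\mathbf e_{k'})$ by Wick's product formula. In the term with $c$ contractions, the two points are joined by the kernel $\dot\Gamma_s\Gamma_s^c$. When $2c<p+p'$, this term therefore has second moment at most
\begin{equation}\label{chaos}
C\,2^{(2c-4)j}\,\widehat{\Gamma_s^{p+p'-2c}}(k-k').
\end{equation}

$a)$ One has $\E\|W_s^{(2)}\|_{H^\varepsilon}^2\le C2^{2(1+\varepsilon)j}$ and $\E\|\dot Y_s\|_{H^\alpha}^2\le C(j+1)2^{(2\alpha-1)j}$. Apply \eqref{hyper}, with $\alpha=9/20$ in the second case. It follows that $\|Y_s\|_{\cC^{2/5}}\lesssim1$.

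$b)$ We use $d(W_sY_s^i)=Y_s^i\,dW_s+iY_s^{i-1}W_s\dot Y_s\,ds$. For $\alpha=9/16$, It\^o's isometry gives
\begin{align*}
\E\Big\|\int_m^nY_s^i\,dW_s\Big\|^2_{H^{-\alpha}}
&=\int_m^n\sum_{k,l}[k]^{-2\alpha}\,\widehat{\dot\Gamma}_s(k-l)\,\E|\widehat{Y_s^i}(l)|^2ds\\
&\le C\int_m^n2^{(1-2\alpha)j}\,\E\|Y_s^i\|_{L^2}^2\,ds\le C2^{-m/8}.
\end{align*}
The function $W_s\dot Y_s$ has frequencies $|k|\le2^{j+1}$. By \eqref{chaos} with $(p,p')=(1,3)$, its Fourier coefficients have second moment at most $C(j+1)2^{-2j}[k]^{-1}$. Hence
\[
\E\|W_s\dot Y_s\|^2_{H^{-1/4}}\le C(j+1)2^{-j/2}.
\]
Multiplication by an element of the algebra $\cC^{2/5}$ is bounded on $H^{-1/4}$. So the term in $ds$ also decays geometrically in $L^2$, with values in $H^{-\alpha}$, and \eqref{hyper} gives $b)$.

$c)$ Let $\Sigma_s$ be the convolution by $18\dot\Gamma_s\Gamma_s^2$. Its symbol at $0$ is $\dot\gamma_s$. One has
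\begin{gather*}
\|\widehat{\Gamma_s^2}\|_{\ell^2}\le C2^{j/2},\qquad\|\widehat{\dot\Gamma}_s\|_{\ell^2}\le C2^{-j/2},\\
\|\widehat{\dot\Gamma}_s(\cdot+k)-\widehat{\dot\Gamma}_s\|_{\ell^2}\le C2^{-j}|k|^{1/2}\qquad(|k|\le 2^j).
\end{gather*}
The last bound holds because the translation moves at most $C|k|4^j$ lattice points across the boundary of the shell, and changes the value at the other points of the shell by at most $C|k|2^{-3j}$. By Cauchy--Schwarz, $\dot\gamma_s$ is bounded and the symbol of $\dot\gamma_s-P_j\Sigma_s$ is at most
\[
C\min\big(1,(2^{-j}[k])^{1/2}\big)\le C(2^{-j}[k])^{1/8}
\]
in absolute value. The terms with two contractions show that the first chaos component of $X_s$ is $(\dot\gamma_s-P_j\Sigma_s)W_n$, and that $\E U_s=\dot\gamma_s-P_j\Sigma_s$. Both are $\lesssim 2^{-j/8}$ in the stated norms, since $\sum[k]^{1/4-2-3/2}<\infty$.

By \eqref{chaos}, the Fourier coefficients of the rest of $X_s$ have second moment at most $C(j+1)2^{-2j}$. They vanish for $|k|\ge2^j$, so they contribute at most $C(j+1)2^{-j/2}$ to $\E\|X_s\|^2_{H^{-3/4}}$.

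Again by \eqref{chaos}, the matrix entries of $U_s-\E U_s$ have second moment at most $C2^{-2j}$. Its compression to the frequencies $|k|\le2^{j/6}$ thus has Hilbert--Schmidt norm $\lesssim2^{-j/2}$ on $L^2$. The other three blocks have norm from $H^{1/4}$ to $H^{-1/4}$ at most
\[
2^{-j/24}\|U_s-\E U_s\|_{L^2\to L^2}\le C2^{-j/24}\big(1+2^{-2j}\|W_s^{(2)}\|^2_{L^\infty}\big),
\]
and $a)$ applies.
\endproof

\subsection{Comparison with the classical cost}
The classical cost of a control is
\[
\Icl(\ell)=\E\Big[\tfrac12\langle\varphi,\varphi\rangle+\langle\varphi,v\rangle+\tfrac12\int_{j_0}^n\langle\ell_s,\ell_s\rangle\,ds+V(\varphi+v)\Big].
\]
It contains no counterterm.

\begin{prop}\label{compare}
Fix $j_0$ and $R,t_0,\delta>0$. There is $C$, independent of $n$, such that for $|t|\le t_0$, $\|\varphi\|\le R$ and every admissible control
\begin{equation}\label{key}
|\cI_n(\ell)-\Icl(\ell)|\le C|\hbar|+\delta\,\E\,\cE .
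\end{equation}
Moreover, for fixed $t$ and $\varphi\in H_{j_0}$, there is a sequence $\varepsilon_m\to0$ such that, if $j_0\le m\le n$ and $\ell$ vanishes after time $m$,
\begin{equation}\label{cauchy}
|\cI_n(\ell)-\cI_m(\ell)|\le\varepsilon_m(1+\E\,\cE).
\end{equation}
\end{prop}
\proof
Put $M=1+|z|\cE$. We denote by $\cW$ any random variable which does not depend on the control and satisfies $\cW\lesssim1$. We shall write $z(\cI_n-\Icl)$ as a sum of expectations of terms bounded by $\cW M^{15/16}$. Then \eqref{key} follows from Young's inequality.

Write $W,Y,\zeta$ for the values at time $n$. By \eqref{drive},
\[
\zeta=\eta+t^3Y,\qquad\eta=\varphi+w,\qquad w=v-tW_{j_0}+t^2r,\qquad r=-tY_{j_0}-\int_{j_0}^n\bar q_s\,ds .
\]
Since $\|\bar q_s\|_{H^{3/4}}\le C2^{-j/8}$, one has $\|r\|_{H^{3/4}}\le\cW$. Also $\|v\|\le|t|M^{1/2}$ and $\|v\|_{L^4}\le|t|^{1/2}M^{1/4}$. The embedding $H^{3/4}\subset L^4$ and interpolation between $L^2$ and $H^1$ give
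\begin{equation}\label{sizes}
\begin{gathered}
\|w\|_{H^{3/4}}\le\cW|t|M^{1/2},\qquad\|w\|_{L^4}\le\cW|t|^{1/2}M^{1/4},\\
\|w\|_{H^{3/4}}+\|\eta\|_{H^{3/4}}+\|\zeta\|_{H^{1/4}}\le\cW M^{7/16},\qquad\|\zeta\|_{L^2}\le\cW M^{1/4}.
\end{gathered}
\end{equation}

\emph{Cancellation of the divergences.} The binomial formula for Wick powers gives
\begin{align*}
\E V_n(\phi_n)=\E\Big[V(\zeta)&+\int\big(t^3W^{(3)}\zeta+\tfrac32t^2W^{(2)}\zeta^2+tW(\zeta^3+a\zeta)\big)\\
&+t^4\gamma_n\int\big(tW\zeta+\tfrac12\zeta^2\big)\Big]+t^6e_n-t^8e'_n .
\end{align*}
For $j\ge j_0$ one has $\zeta_j=P_j\zeta$. We extend $q_s=3G_j(W_s^{(2)}P_j\zeta)$ to all $s\in[0,n]$, and put $p_s=t^2q_s-t^3\dot Y_s$. Write
\[
\zeta^2=\sum_j\big(2P_j\zeta\,\Pi_j\zeta+(\Pi_j\zeta)^2\big).
\]
The martingale property of the Wick powers and \eqref{dual} give
\begin{equation}\label{mart}
\begin{split}
&\E\int\big(t^3W^{(3)}\zeta+\tfrac32t^2W^{(2)}\zeta^2\big)\\
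&\qquad=\E\Big[\int_{j_0}^n\langle p_s,u_s\rangle\,ds+\tfrac32t^2\sum_{j<n}\int W_{j+1}^{(2)}(\Pi_j\zeta)^2\Big]+O(|t|^2).
\end{split}
\end{equation}
The error comes from the shells $j<j_0$. It involves only $x-tW_{j_0}$ and the $W_s$ with $s\le j_0$, so it depends neither on $n$ nor on $\ell$. Next,
\begin{gather*}
\tfrac12\langle u_s,u_s\rangle+\langle p_s,u_s\rangle=\tfrac12\langle u_s+p_s,u_s+p_s\rangle-\tfrac12\langle p_s,p_s\rangle,\\
u_s+p_s=\ell_s+\Pi_j\varphi+t^2(q_s-\bar q_s).
\end{gather*}
Up to an error of the same kind, we may integrate $\langle p_s,p_s\rangle$ over $[0,n]$. It then combines with the mass counterterm:
\begin{align*}
-\tfrac12\int_0^n\langle p_s,p_s\rangle\,ds&+t^4\gamma_n\int\big(tW\zeta+\tfrac12\zeta^2\big)\\
&=\int_0^n\Big(-\tfrac12t^6\|\dot Y_s\|^2+t^5\int X_s\zeta+\tfrac12t^4\int\zeta\,U_s\zeta\Big)ds .
\end{align*}
The first term on the right cancels $t^6e_n$ in expectation, because $\frac12\E\|\dot Y_s\|^2=3\int\dot\Gamma_s\Gamma_s^3$.

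Now substitute $\zeta=\eta+t^3Y$ in $\int X_s\zeta$ and in the sum in \eqref{mart}. The terms without $\eta$ have total expectation $\frac32t^8\,\E\int W^{(2)}Y^2$. This follows from $\E\int WY=0$ and from the decomposition used for \eqref{mart}, applied to $Y$. With $d_s=\widehat{\Gamma_s^2}(k)$, Wick's theorem gives
\[
\E\int W^{(2)}Y^2=2\iint_{s'<s}\E\int W_s^{(2)}\dot Y_s\dot Y_{s'}\,ds'ds=18\sum_k\iint_{s'<s}\dot d_s\,\dot d_{s'}d_{s'}\,ds'ds=3\sum_kd_n^3 .
\]
So these terms cancel $-t^8e'_n$. We are left with
\[
z(\cI_n-\Icl)=O(1)+\E(A_1+A_2+A_3+A_4+A_5),
\]
where the $O(1)$ is independent of $n$ and $\ell$, and
\begin{align*}
A_1&=\int_{j_0}^n\big\langle q_s-\bar q_s,\ \ell_s+\Pi_j\varphi+\tfrac12t^2(q_s-\bar q_s)\big\rangle\,ds,\\
A_2&=z\big(V(\zeta)-V(\varphi+v)\big),\qquad A_3=t^{-1}\int W(\zeta^3+a\zeta),\\
A_4&=\tfrac32\sum_{j<n}\int W^{(2)}_{j+1}\,\Pi_j\eta\,\big(\Pi_j\eta+2t^3\Pi_jY\big),\\
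A_5&=\int_0^n\Big(t^3\int X_s\eta+\tfrac12t^2\int\zeta\,U_s\zeta\Big)ds .
\end{align*}

\emph{Estimate of $A_1$.} One has
\[
\|q_s-\bar q_s\|\le2^{-j/16}\|q_s\|^{3/2},\qquad\|q_s\|\le C2^{-j}\|W_s^{(2)}\|_{L^\infty}\|\zeta\|_{L^2}.
\]
By Lemma \ref{gauss} $a)$, $\int\|q_s-\bar q_s\|^2ds\le\cW M^{3/4}$. Hence $|A_1|\le\cW M^{7/8}$.

\emph{Estimate of $A_2$.} Let $\psi=\zeta-\varphi-v=-tW_{j_0}+t^2r+t^3Y$. Then $\|\psi\|_{L^4}\le\cW|t|$, and $\E\,DV(\varphi)\psi=O(|t|^2)$ since $W_{j_0}$ is centered. As $V$ is a continuous quartic polynomial on $L^4$,
\[
|A_2-z\,DV(\varphi)\psi|\le\cW|t|^{-1}\big(|t|+\|v\|_{L^4}+\|v\|_{L^4}^3\big)\le\cW M^{3/4}.
\]
For the middle term we used $\|v\|_{L^4}\le C|t|M^{1/2}$.

\emph{Estimate of $A_3$.} For any functions $D,f_1,f_2,f_3$,
\begin{equation}\label{tri}
\Big|\int Df_1f_2f_3\Big|\le C\|D\|_{\cC^{-5/8}}\sum_{\rm cyclic}\|f_1\|_{H^{3/4}}\|f_2\|_{L^4}\|f_3\|_{L^4}.
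\end{equation}
Indeed, by H\"older's inequality, a translation by $y$ changes $f_1f_2f_3$ in $L^1$ by at most $C|y|^{3/4}$ times this sum. So the sum controls the norm of the product in $B^{3/4}_{1,\infty}\subset B^{5/8}_{1,1}$, whose dual is $\cC^{-5/8}$. Now expand
\[
\zeta^3=\varphi^3+3\varphi^2w+3\varphi w^2+w^3+3t^3Y\eta^2+3t^6Y^2\eta+t^9Y^3,\qquad a\zeta=a\varphi+aw+t^3aY .
\]
The terms $\varphi^3$, $a\varphi$ and $aY$ contribute nothing to $\E A_3$. For $aw$, $\varphi^2w$, $\varphi w^2$ and $w^3$ we apply \eqref{tri} with $D=W$. By \eqref{sizes} their contributions are at most $\cW$ times $M^{1/2}$, $M^{1/2}$, $M^{3/4}$ and $M^{15/16}$ respectively. For the remaining three terms we take $D=WY^i$ and use Lemma \ref{gauss} $b)$ with $m=0$. This gives $\cW M^{7/8}$.

\emph{Estimate of $A_4$ and $A_5$.} One has $\|\Pi_j\eta\|_{L^2}\le\cW2^{-3j/4}M^{7/16}$. Also $\|\Pi_jY\|_{L^2}\le\cW2^{-j/3}$, because $\cC^{2/5}\subset H^{1/3}$. By Lemma \ref{gauss} $a)$ the series $A_4$ converges geometrically and $|A_4|\le\cW M^{7/8}$. The same bound holds for $A_5$ by Lemma \ref{gauss} $c)$. This proves \eqref{key}.

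For \eqref{cauchy} we compare the same expansion for the cutoffs $m$ and $n$. The classical cost, the $O(1)$ term, $v$ and $M$ are the same in both. The differences are of two kinds. First, $A_1$, $A_4$ and $A_5$ acquire the shells $j\ge m$, where the above bounds decay geometrically. Second, the factors change: $w$ and $\eta$ in $H^{3/4}$, $Y$ in $\cC^{2/5}$, $WY^i$ in $\cC^{-5/8}$, and $X_s$ for $s<m$ by $\dot\gamma_s(W_n-W_m)$ in $H^{-3/4}$. Each change is at most $\cW2^{-\kappa m}$, after decreasing $\kappa$ if necessary. The terms $A_2,\dots,A_5$ are multilinear in these factors, and bounded in these norms. So the total difference is at most $C(m+1)2^{-\kappa m}\,\E M$.
\endproof

\subsection{Removal of the cutoff}

\begin{prop}\label{limit}
$(1)$ For $x\in H_{j_0}$ and $z>0$, the sequence $Z_n(x,z)$ has a positive limit.

\noindent$(2)$ The $Z_n(z)$ converge locally uniformly on $|\theta|<3\pi/2$ to a holomorphic function $Z(z)$. One has $|Z(z)|\le Ce^{C|z|}$ for $|z|\ge1$, $|\theta|\le\pi$.

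\noindent$(3)$ For $z\ge1$ and $\varepsilon>0$ one has $Z_n(z)\le C_\varepsilon e^{-z(\min S-\varepsilon)}$ uniformly in $n$. Moreover $Z(z)\ge ce^{-z\min S}$ with $c>0$.
\end{prop}
\proof
Take $\varphi=x$, and restrict $z$ to $|\theta|\le\theta_0<3\pi/2$, $|z|\ge t_0^{-2}$. For a control with values in $\omega H$, \eqref{omega} and Young's inequality give $\re(z\Icl)\ge|z|(c\,\E\cE-C)$. By \eqref{key}, with other constants independent of $n$,
\begin{equation}\label{coercive}
\re\big(z\,\cI_n(\ell)\big)\ge|z|(c\,\E\,\cE-C).
\end{equation}

$(1)$ Let $\ell$ be the control given by Theorem \ref{var} $(1)$ for the cutoff $m$. It is real, and
\[
z\,\cI_m(\ell)\le-\log Z_m(x,z)\le z\,\cI_m(0)\le C .
\]
By \eqref{coercive}, both $\E\cE$ and $\log Z_m(x,z)$ are bounded independently of $m$. Extend $\ell$ by zero. Theorem \ref{var} $(3)$ and \eqref{cauchy} give $\log Z_n(x,z)\ge\log Z_m(x,z)-C\varepsilon_m$ for all $n\ge m$. A bounded sequence with this property converges.

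$(2)$ Take $j_0=0$. Theorem \ref{var} $(1)$ and \eqref{coercive} give $|Z_n(z)|\le e^{C|z|}$. Convergence follows from $(1)$ and Vitali's theorem.

$(3)$ Take $j_0=0$, $\varphi=0$ and a real control. The random variable $S'=\frac12\int\|\ell_s\|^2ds+V(v)$ satisfies $S'\ge S(v)\ge\min S$ and $\cE\le C(S'-\min S+1)$. Thus $S'-\delta\cE\ge\min S-\varepsilon$ for small $\delta$. The upper bound follows from Theorem \ref{var} $(1)$ and \eqref{key}. For the lower bound take $\ell=0$ and $\varphi=P_n\varphi_0$, where $\varphi_0$ minimizes $S$. Theorem \ref{var} $(3)$ gives $\log Z_n(z)\ge-zS(P_n\varphi_0)-C$.
\endproof

\section{Integral of Teichm\"uller lifts}\label{lapsect}

\subsection{Distributions of finite type}

\begin{defn}\label{ft}
A distribution on $\R$ is of \emph{finite type} if it is a derivative $\partial^rB$, $r\ge0$, of a locally bounded real function $B$ with the following properties.

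\noindent$a)$ $B$ vanishes near $-\infty$.

\noindent$b)$ $B$ is real analytic outside a finite set. On each side of a point $\xi_0$ of this set, it is a polynomial in $\log|\xi-\xi_0|$ whose coefficients are convergent Puiseux series in $|\xi-\xi_0|$.

\noindent$c)$ Near $+\infty$, $B$ extends holomorphically to a horizontal half-strip, where it is $O(e^{\varepsilon|\xi|})$ for every $\varepsilon>0$.
\end{defn}

We write $\cL\mu(z)=\langle\mu,e^{-z\xi}\rangle$ for the Laplace transform. For $\mu=\partial^rB$ it equals $z^r\int e^{-z\xi}B(\xi)\,d\xi$, and it is defined for $\re z>0$.

A function is called \emph{constructible} if it is a finite sum of products of globally subanalytic functions and of logarithms of positive globally subanalytic functions. By Puiseux's theorem, the constructible functions on a bounded interval are those which satisfy $b)$ there, endpoints included. We shall use the following theorem of Cluckers and Miller \cite{CM}, which extends \cite{CLR}: if $g(\xi,y)$ is constructible and is integrable in $y\in\R^m$ for every $\xi$, then $\int g(\xi,y)\,dy$ is constructible.

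\subsection{Integration of the high frequencies}\label{high}
Fix $\Lambda>0$ and choose $R\ge1$ with
\begin{equation}\label{R}
\tfrac12R+\inf V\ge\Lambda+3 .
\end{equation}
In particular $S\ge\Lambda+3$ where $\|\phi\|\ge R$. We take $j_0$ large in terms of $R$, and put $E=H_{j_0}$. The small parameter is provided by
\begin{equation}\label{small}
\|v\|_{L^4}\le\varepsilon_0\|v\|\qquad\forall\,v\in E^\perp_\C,\qquad\varepsilon_0=C2^{-j_0/4}.
\end{equation}

For $x\in E_\C$ with $\|x\|<R+1$, and $j_0\le n\le\infty$, consider the map
\[
y\mapsto-(P_n-P_{j_0})\nabla V(x+y).
\]
By \eqref{small} it is a contraction of the unit ball of $E_\C^\perp$, uniformly in $x$ and $n$. Let $y_n(x)$ be its fixed point, and put
\[
\psi_n(x)=x+y_n(x),\qquad f_n(x)=S(\psi_n(x)),\qquad f=f_\infty .
\]
These functions are holomorphic in $x$ and converge locally uniformly as $n\to\infty$. The point $\psi_n(x)$ is critical for $S$ along $(P_n-P_{j_0})H_\C$.

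For real $x$, \eqref{small} shows that $S$ is uniformly convex on $x+E^\perp$, so $\psi_n(x)$ is the unique minimum on its fibre. Consequently $P_{j_0}$ identifies the critical points of $S$ with $S\le\Lambda+2$ with those of $f$ in $\|x\|<R$ with $f\le\Lambda+2$. This identification preserves critical values, nondegeneracy and the Morse index.

\begin{lem}\label{finite}
The action $S$ has finitely many critical values.
\end{lem}
\proof
At a critical point one has $\|\phi\|^2+\int(\phi^4+a\phi^2-J\phi)=0$. So the critical points form a bounded set, and for large $\Lambda$ they all satisfy $S\le\Lambda$. A real analytic function of finitely many variables has finitely many critical values on a compact set.
\endproof

\begin{lem}\label{amplitude}
Let $j_0$ be large enough, and put $\alpha_n(x,z)=e^{zf_n(x)}Z_n(x,z)$. There is $C$, independent of $n$, such that for $x\in E_\C$, $\|x\|<R+1$, $|z|\ge1$ and $|\theta|\le\pi$,
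\[
|\alpha_n(x,z)|\le C,\qquad\big|\alpha_n(x,|z|e^{i\pi})-\alpha_n(x,|z|e^{-i\pi})\big|\le Ce^{-|z|/64}.
\]
\end{lem}
\proof
Take $\varphi=\psi_n(x)$ and $\delta=1/128$. Since $\varphi$ is critical along the high frequencies, the terms linear in $v$ cancel and
\[
\Icl(\ell)-f_n(x)=\E\Big[\tfrac12\int_{j_0}^n\langle\ell_s,\ell_s\rangle\,ds+\tfrac14\int v^4\Big]+\E\int\Big(\varphi v^3+\tfrac12(3\varphi^2+a)v^2\Big).
\]
The last integral is at most $\delta\|v\|_{L^4}^4+C_R\|v\|_{L^4}^2$ in modulus. By \eqref{small} this is at most $\delta\cE$ for large $j_0$. Let $Q$ be the expression in square brackets. Then \eqref{key} gives
\begin{equation}\label{lower}
\re\big(z(\cI_n(\ell)-f_n(x))\big)\ge\E\big[\re(zQ)-2\delta|z|\cE\big]-C .
\end{equation}
For the control of Theorem \ref{var} $(1)$, one has $\re(zQ)\ge\frac18|z|\cE$ by \eqref{omega}, since $\cos(\theta/3)\ge\frac12$. This gives the first bound.

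For the control of Theorem \ref{var} $(2)$, one still has $\re(z\langle\ell_s,\ell_s\rangle)\ge\frac12|z|\|\ell_s\|^2$ at all times. Write $v=v'+v''$, where $v'$ is accumulated before $\tau$. Then $\|v'\|_{L^4}\le\varepsilon_0$ and $\re(z\int v''^{\,4})=\frac12|z|\|v''\|_{L^4}^4$. By Young's inequality, with an absolute constant $C_0$,
\[
\re\Big(z\int v^4\Big)\ge|z|\big(\tfrac14\|v\|_{L^4}^4-C_0\varepsilon_0^4\big).
\]
Since $\cE\ge1$, it follows that $\re(zQ)\ge\frac1{32}|z|\cE$ for large $j_0$. The right side of \eqref{lower} is then at least $|z|/64-C$.
\endproof

\begin{lem}\label{borel}
There are functions $b_n(x,\sigma)$, holomorphic for $\|x\|<R+1$, $\re\sigma>-1/128$ and bounded there by $Ce^{|\sigma|}$ uniformly in $n$, such that
\begin{equation}\label{alphab}
\alpha_n(x,z)=z\int_0^\infty e^{-z\sigma}b_n(x,\sigma)\,d\sigma\qquad\forall\,z>1 .
\end{equation}
They converge locally uniformly to a function $b$, which is real for real arguments.
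\end{lem}
\proof
Put
\[
b_n(x,\sigma)=\frac1{2\pi i}\int e^{w\sigma}\alpha_n(x,w)\frac{dw}w .
\]
The path comes from $-\infty$ with argument $-\pi$, follows the unit circle, and returns with argument $\pi$. The two half-lines contribute only through the jump of $\alpha_n$. So Lemma \ref{amplitude} gives the holomorphy and the bound. Formula \eqref{alphab} is Cauchy's formula for $\alpha_n(x,w)/w$ in the region $|w|>1$, $|\arg w|<\pi$. By Proposition \ref{limit} $(1)$ and the injectivity of the Laplace transform, all limit points of the normal family $(b_n)$ agree for real $x$ and $\sigma>0$. Hence they agree everywhere.
\endproof

The dimension of $E$ is odd; call it $2d-1$. We add one real variable $x_0$, and put $\tilde x=(x,x_0)$ and $\tilde f(\tilde x)=f(x)+\frac12x_0^2$. Define
\begin{equation}\label{B}
B(\xi)=(2\pi)^{-d}\int_{\|x\|\le R,\ \tilde f(\tilde x)\le\xi}b\big(x,\xi-\tilde f(\tilde x)\big)\,d\tilde x .
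\end{equation}

\begin{prop}\label{reduction}
The function $B$ vanishes below $\min S$ and is constructible on bounded intervals. It is analytic at each $\xi\le\Lambda$ which is not a critical value of $S$. The compactly supported distribution $\mu_\Lambda=\partial^{d+1}(1_{\xi\le\Lambda+1}B)$ satisfies
\[
Z(z)=\cL\mu_\Lambda(z)+O(e^{-\Lambda z}),\qquad z\to+\infty .
\]
\end{prop}
\proof
The first assertion follows from $f\ge\min S$ and the theorem of Cluckers and Miller. By \eqref{R}, the set $\{\tilde f\le\Lambda+2\}$ is compact and does not meet $\|x\|=R$. Near a regular value, choose a slightly smaller $\xi_1$ and split \eqref{B} along $\tilde f=\xi_1$. The part $\tilde f\le\xi_1$ is analytic in $\xi$ because $b$ is. The flow of $\nabla\tilde f/|\nabla\tilde f|^2$ identifies the other part analytically with $\{\tilde f=\xi_1\}\times[\xi_1,\xi]$. So its contribution is analytic too.

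We next bound the part $\|x\|>R$ of \eqref{fubini}. Choose finitely many unit vectors $e\in E$ such that each such $x$ satisfies $\langle e,x\rangle\ge R/2$ for one of them. Inserting the factor $e^{z\langle e,x\rangle}$ amounts to changing the source $J$. The new action $S-\langle e,\cdot\rangle$ is at least $\inf V-\frac12$. By Proposition \ref{limit} $(3)$ and \eqref{R}, the part in question is $O(e^{-(\Lambda+2)z})$ uniformly in $n$.

In the remaining part we insert \eqref{alphab} and the Gaussian integral in $x_0$, and let $n\to\infty$. With $\xi=\tilde f+\sigma$ this gives
\[
Z(z)=z^{d+1}\int e^{-z\xi}B(\xi)\,d\xi+O(e^{-(\Lambda+2)z}).
\]
Finally $B(\xi)=O(e^{2\xi})$, so the range $\xi>\Lambda+1$ contributes $O(e^{-\Lambda z})$.
\endproof

\subsection{The exact formula}
Proposition \ref{reduction} describes $Z$ up to errors smaller than any prescribed exponential. The analytic continuation removes these errors, by an argument based on P\'olya's representation of entire functions of exponential type \cite{Bo}.

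\begin{lem}\label{polya}
Let $Z$ be holomorphic for $|\arg z|<\pi$, with $|Z(z)|\le Ce^{A|z|}$ for $|z|\ge1$. Assume that for each $\Lambda>0$ there is a compactly supported distribution $\mu_\Lambda$ with $Z-\cL\mu_\Lambda=O(e^{-\Lambda z})$ as $z\to+\infty$. Then $Z=\cL\mu$ on $\re z>0$, where
\begin{equation}\label{split}
\mu=\rho_0+1_{[\xi_1,\infty)}\,\nu .
\end{equation}
Here $\rho_0$ is a compactly supported distribution, and $\nu$ is holomorphic on the sector $\re\xi-|\im\xi|>\xi_1-1$ and is $O(e^{\varepsilon|\xi|})$ there for all $\varepsilon>0$. Moreover $\mu=\mu_\Lambda$ on $(-\infty,\Lambda)$ for all large $\Lambda$.
\end{lem}
\proof
Let $L_r$ be the path formed by the rays $\arg w=\pm3\pi/4$, $|w|\ge r$, and the arc of radius $r$ joining them through $r$, oriented upwards. Take $\xi_1=\sqrt2A+2$ and
\[
\nu(\xi)=\frac1{2\pi i}\int_{L_r}e^{w\xi}Z(w)\,dw .
\]
This converges on the stated sector and does not depend on $r$. Taking $r=\varepsilon$ gives the bound on $\nu$. For $\re z>0$, compute the Laplace transform of $1_{[\xi_1,\infty)}\nu$ using a small $r$, and then push the arc across $z$. One gets
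\[
\Phi(z):=Z(z)-\int_{\xi_1}^\infty e^{-z\xi}\nu(\xi)\,d\xi=\frac1{2\pi i}\int_{L_r}\frac{e^{(w-z)\xi_1}}{w-z}Z(w)\,dw\qquad(r>|z|).
\]
Thus $\Phi$ is entire. The choice $r=|z|+1$ gives $|\Phi(z)|\le Ce^{A'|z|}$ for some $A'>\xi_1$.

Let $\Lambda>A'$ and $\rho=\mu_\Lambda-1_{[\xi_1,\Lambda]}\nu$, so that $\Phi-\cL\rho=O(e^{-\Lambda z})$. For $\re\lambda$ very negative, put
\[
\Phi^*(\lambda)=\int_0^\infty e^{\lambda z}\Phi(z)\,dz,\qquad\rho^*(\lambda)=\int_0^\infty e^{\lambda z}\cL\rho(z)\,dz=\Big\langle\rho,\frac1{\xi-\lambda}\Big\rangle .
\]
Integrating the Taylor series of $\Phi$ shows that $\Phi^*$ extends to $|\lambda|>A'$ and vanishes at infinity. The difference $\Phi^*-\rho^*$ extends to $\re\lambda<\Lambda$. Hence the Cauchy transform $\rho^*$ has no jump across $(-\infty,-A')$ or $(A',\Lambda)$, and $\rho$ vanishes on these intervals.

Write $\rho=\rho_0+\rho_1$, with supports in $[-A',A']$ and $[\Lambda,\infty)$. The function $\Phi^*-\rho_0^*$ is holomorphic for $|\lambda|>A'$. Being equal to $(\Phi^*-\rho^*)+\rho_1^*$, it also extends to $\re\lambda<\Lambda$. It is therefore entire, and it vanishes at infinity, so it is zero. Thus $\Phi=\cL\rho_0$. In particular $\rho_0$ does not depend on $\Lambda$, and all the assertions follow.
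\endproof

\begin{thm}\label{main}
For all smooth real $a$ and $J$ there is a unique distribution $\mu$ of finite type such that
\[
Z(z)=\cL\mu(z)\qquad\forall\,z,\ \re z>0 .
\]
The smallest point of its support is $\min S$. It is real analytic outside the finite set of critical values of $S$.
\end{thm}
\proof
By Propositions \ref{limit} and \ref{reduction}, Lemma \ref{polya} applies. Fix $\Lambda$ large, beyond $\xi_1$, the support of $\rho_0$ and the critical values. Consider the $(d+1)$-fold primitive of $\mu$ which vanishes near $-\infty$. It equals $B$ on $(-\infty,\Lambda)$, and it is an iterated primitive of $\nu$ on a half-line overlapping this one. So $\mu$ is of finite type, with singularities only at critical values. It vanishes below $\min S$. By the lower bound in Proposition \ref{limit} $(3)$, it cannot vanish near $\min S$. Uniqueness is the injectivity of $\cL$.
\endproof

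\section{Classical solutions and the singularities of $\mu$}

Let $\varphi$ be a nondegenerate critical point of $S$, of Morse index $\iota(\varphi)$. We use \S\ref{high} with $\Lambda$ as in the last proof. Since $f_n\to f$, the restriction of $S$ to $H_n$ has for large $n$ a nondegenerate critical point $\varphi_n$ tending to $\varphi$. Expand the integrand of \eqref{Zn} at $\varphi_n$ and integrate term by term by Wick's rule, replacing the Hessian determinant by its absolute value. This gives the loop expansion
\[
e^{-zS(\varphi_n)}\sum_{m\ge0}c_m(\varphi_n)\hbar^m .
\]
Each coefficient is a determinant factor times a finite sum of Feynman graphs, counterterms included.

\begin{lem}\label{loops}
The limits $c_m(\varphi)=\lim_nc_m(\varphi_n)$ exist, and $c_0(\varphi)>0$. They are the coefficients of the loop expansion, at the corresponding critical point, of the formal integral
\begin{equation}\label{formal}
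\Big(\frac z{2\pi}\Big)^d\int e^{-z\tilde f(\tilde x)}\sum_m\partial_\sigma^mb(x,0)\,z^{-m}\,d\tilde x .
\end{equation}
\end{lem}
\proof
Fix $n$ and a real $x$. By \eqref{alphab}, $\sum\partial_\sigma^mb_n(x,0)z^{-m}$ is the asymptotic expansion of $\alpha_n(x,z)$. By Laplace's method it is also the loop expansion of the integral over the fibre, at its unique minimum $\psi_n(x)$. In finite dimension a loop expansion may be computed first along the fibres and then on the base, by the Morse lemma with parameters. So the $c_m(\varphi_n)$ are given by \eqref{formal} with $f_n,b_n$ in place of $f,b$. Each depends continuously on finitely many derivatives of these functions, and so it converges.

For $m=0$, Wick ordering turns the determinant into the Carleman--Fredholm determinant:
\[
c_0(\varphi_n)=|{\det}_2(1+K_n)|^{-1/2},\qquad K_n=P_n(1-\Delta)^{-1}(3\varphi_n^2+a)P_n .
\]
By the first bound in \eqref{kernels}, the operator $(1-\Delta)^{-1}g$ on $H$ has Hilbert--Schmidt norm at most $C\|g\|_{L^2}$. So ${\det}_2(1+K_n)$ is bounded, and $c_0(\varphi)>0$.
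\endproof

Let $\Omega$ be the primitive of $\mu$ which vanishes near $-\infty$. It plays the role of the renormalized volume of $\{S\le\xi\}$, and $Z(z)=z\cL\Omega(z)$.

\begin{thm}\label{inst}
For each nondegenerate critical point $\varphi$, the series $\beta_\varphi(\sigma)=\sum c_m(\varphi)\sigma^m/m!$ has a positive radius of convergence. If all critical points with $S(\varphi)=\xi_0$ are nondegenerate, then they are finite in number, and near $\sigma=0$
\begin{equation}\label{sing}
\Omega(\xi_0+\sigma)=\sum_{S(\varphi)=\xi_0}\beta_\varphi(\sigma)\,\Theta_{\iota(\varphi)}(\sigma)+h(\sigma),
\end{equation}
with $h$ analytic and $\Theta_\iota$ as in \eqref{singintro}.
\end{thm}
\proof
Near $\xi_0=S(\varphi)$ one has $\Omega=\partial^dB$. Let $B_\varphi$ be the part of \eqref{B} which comes from a small closed ball, in analytic Morse coordinates, around the critical point of $\tilde f$ corresponding to $\varphi$. It is constructible.

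The value $\xi_0$ is regular for $\tilde f$ on the boundary sphere. Hence $B_\varphi$ changes near $\xi_0$ only by a $C^\infty$ function if we replace the ball by a smooth cutoff $\chi$ equal to $1$ near its centre. We may also multiply $b(x,\sigma)$ by a cutoff $\chi_1(\sigma)$ equal to $1$ on a large interval. The modified function has compact support, and its Laplace transform is
\[
(2\pi)^{-d}\int\chi(\tilde x)e^{-z\tilde f(\tilde x)}\int_0^\infty e^{-z\sigma}\chi_1(\sigma)b(x,\sigma)\,d\sigma\,d\tilde x .
\]
Let $z=iy$ with $y\to+\infty$. Integrate by parts in $\sigma$, and apply the stationary phase formula in $\tilde x$. Each negative direction of the Hessian contributes a factor $i$. By Lemma \ref{loops}, the transform multiplied by $z^d$ has the asymptotic expansion
\[
i^{\iota}e^{-z\xi_0}\sum_mc_m(\varphi)z^{-m-1},\qquad\iota=\iota(\varphi).
\]
On the other hand $\sigma^m\Theta_\iota(\sigma)/m!$, cut off smoothly away from $0$, has transform $i^\iota z^{-m-1}+O(y^{-\infty})$. All functions are real, so the behaviour for $y\to-\infty$ follows by conjugation. By Fourier inversion, for every $p$ the distribution
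\[
\partial^dB_\varphi(\xi_0+\sigma)-\Theta_\iota(\sigma)\sum_{m\le p}c_m(\varphi)\frac{\sigma^m}{m!}
\]
is of class $C^p$ near $0$. Thus on both sides of $0$, $\partial^dB_\varphi$ has the asymptotic expansion $\beta_\varphi\Theta_\iota+h_\varphi$, with the same formal power series $h_\varphi$.

But $\partial^dB_\varphi$ also has convergent one-sided expansions in powers and logarithms. By uniqueness of asymptotic expansions, $\beta_\varphi$ and $h_\varphi$ converge. Hence $\partial^dB_\varphi=\beta_\varphi\Theta_\iota+h_\varphi$ near $0$.

If all critical points at the level $\xi_0$ are nondegenerate, they are isolated in a compact set, so they are finite in number. Near $\xi_0$ the function $B-\sum B_\varphi$ is smooth and constructible, and therefore analytic.
\endproof

\begin{cor}\label{conseq}
Assume that all critical points of $S$ are nondegenerate.

\noindent$(1)$ Their actions, indices and loop expansions determine $Z(z)$ for all $z$.

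\noindent$(2)$ If there is only one critical point $\varphi$, then $\beta_\varphi$ continues analytically along $[0,\infty)$ and
\begin{equation}\label{borelsum}
Z(z)=e^{-zS(\varphi)}\,z\int_0^\infty e^{-z\sigma}\beta_\varphi(\sigma)\,d\sigma\qquad\forall\,z>0 .
\end{equation}
If there are several, with distinct critical values, then $Z$ is not the Borel sum of its expansion at the minimum.

\noindent$(3)$ As $y\to+\infty$, one has the stationary phase formula
\[
Z(iy)\sim\sum_\varphi i^{\iota(\varphi)}e^{-iyS(\varphi)}\sum_mc_m(\varphi)(iy)^{-m}.
\]
\end{cor}
\proof
$(1)$ Start from $\Omega=0$ below $\min S$. At each critical value, the function $h$ in \eqref{sing} is determined by the values of $\Omega$ on the left. Then \eqref{sing} gives $\Omega$ on the right, and one continues analytically up to the next critical value.

$(2)$ At the minimum $h=0$, so $\Omega(S(\varphi)+\sigma)=\beta_\varphi(\sigma)$ for small $\sigma>0$. With a single critical point this gives \eqref{borelsum}. Conversely, \eqref{borelsum} for large $z$ forces $\Omega$ to be analytic beyond $\min S$. Since $c_0>0$, this contradicts \eqref{sing} at any other critical value.

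$(3)$ In \eqref{split}, turn the half-line of integration to $\xi_1+e^{-i\pi/8}\R_+$. The formula $Z=\cL\mu$ then extends to $z=iy$. Integration by parts shows that $Z(iy)=\cL(\chi\mu)(iy)+O(y^{-\infty})$, where $\chi$ is a smooth cutoff equal to $1$ on a large interval. The expansion of this Fourier transform is given by the singularities \eqref{sing}.
\endproof

\begin{example}{\rm
If $a>-1$ the action is uniformly convex, so \eqref{borelsum} holds for every source and every $\hbar>0$.

Now take the double well $a=-1-m$, $J=0$, with a constant $0<m<1$. Multiply the equation $-\Delta\phi+\phi^3=m\phi$ by $\phi-\int\phi$ and integrate. This gives $\int|\nabla\phi|^2\le m\int(\phi-\int\phi)^2$, so $\phi$ is constant. The critical points are thus the minima $\pm\sqrt m$, of action $-m^2/4$, and the point $0$, of index one. All three are nondegenerate. The Borel transform of the loop expansion at a minimum therefore continues analytically along $[0,m^2/4)$, and has a logarithmic singularity at $m^2/4$. This expansion is not Borel summable, and the singularity is given by the loop expansion at the top of the barrier.}
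\end{example}

\section{The field $\run$}\label{runsect}

Let $\cA$ be the set of functions $T\mapsto\cL\mu(1/T)$ on $(0,\infty)$, with $\mu$ of finite type.

\begin{lem}\label{ring}
The set $\cA$ is an algebra over $\R$. For each nonzero $f\in\cA$ there are $c\in\R^\times$, $\xi_0\in\R$, $r\in\Q$ and $p\in\Z$ such that
\begin{equation}\label{leading}
f(T)\sim c\,e^{-\xi_0/T}\,T^r\log^p(1/T),\qquad T\to0 .
\end{equation}
\end{lem}
\proof
Let $B_1,B_2$ be as in Definition \ref{ft}. Their convolution satisfies $a)$, and it is constructible on bounded intervals by the theorem of Cluckers and Miller. To check $c)$, cut both functions at a large real point $\xi_1$. The terms involving a compactly supported piece clearly satisfy $c)$. The remaining term is
\[
\int_{\xi_1}^{\xi-\xi_1}B_1(\sigma)B_2(\xi-\sigma)\,d\sigma,
\]
which extends to a half-strip by integrating along the segment. So $B_1*B_2$ satisfies $a)$, $b)$, $c)$, and $\cA$ is stable under products. Convolution with $1_{[0,\infty)}$ shows that the order of the derivative in Definition \ref{ft} can always be raised. Hence $\cA$ is stable under sums.

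Finally let $\xi_0$ be the smallest point of the support of $B$. The expansion of $B$ on the right of $\xi_0$ converges, so it is not zero. Its leading term gives \eqref{leading}.
\endproof

\begin{defn}
We let $\run$ be the field of fractions of the integral domain $\cA$.
\end{defn}

Every nonzero $f\in\run$ satisfies \eqref{leading}. We define its residue by
\[
\epsilon(f)=\sign(c)\,e^{-\xi_0}=\lim_{T\to0}\sign(f(T))\,|f(T)|^T,\qquad\epsilon(0)=0 .
\]
Recall that Viro's hyperfield of tropical reals \cite{Vi} is $\R$ with its usual product and the following multivalued sum. The sum of $x$ and $-x$ is the interval $[-|x|,|x|]$. In all other cases the sum is the term of larger absolute value. We write $Z_J$ and $S_J$ to display the dependence on the source.

\begin{thm}\label{field}
$(1)$ The field $\run$ is ordered by the sign near $T=0$. The map $\epsilon$ is a homomorphism onto the hyperfield of tropical reals. It has the multiplicative section $\tau(x)=\sign(x)|x|^{1/T}$.

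\noindent$(2)$ The maps $f(T)\mapsto f(T/\lambda)$, $\lambda>0$, are automorphisms of $\run$. Through $\epsilon$ and $\tau$ they correspond to the Frobenius maps $x\mapsto\sign(x)|x|^\lambda$. Their common fixed field is $\R$.

\noindent$(3)$ For all smooth real $a$ and $J$, the generating function $Z_J/Z_0$ of the $\Phi^4_3$ theory, as a function of $T=\hbar$, belongs to $\run$. Its residue is $\exp(\min S_0-\min S_J)$.
\end{thm}
\proof
$(1)$ By \eqref{leading}, a nonzero element has a constant sign near $0$, and $\epsilon$ is multiplicative. In a sum, the term with the larger exponential rate dominates. Two terms with the same rate and the same sign cannot cancel, and the rate of a sum never exceeds both rates. This is the compatibility with the tropical sum. The function $\tau(e^{-\xi})$ is the transform of the Dirac mass at $\xi$.

$(2)$ Definition \ref{ft} is invariant under dilations of $\xi$. The compatibilities follow from \eqref{leading}. A function invariant under all dilations of $T$ is constant.

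$(3)$ This follows from Theorem \ref{main}.
\endproof

In particular, take any real polynomial in $\hbar$, in exponentials $e^{-\xi/\hbar}$ and in the integrals $Z$ of finitely many actions \eqref{action}. It either vanishes identically or has an equivalent of the form \eqref{leading}. No cancellation between such integrals can leave a remainder which oscillates, or which is smaller than every exponential.

\begin{rem}{\rm
It is asked in \cite{C} that $f(T)^T$ have an asymptotic expansion in powers of $T$. By Theorem \ref{inst}, this holds for $f=Z_J/Z_0$ when the absolute minima of $S_J$ and $S_0$ are nondegenerate. It fails in general.

Take $a=-1$ and a constant $J\ne0$. Then $S_J$ has a unique minimum, which is nondegenerate. For $S_0$, apply Theorem \ref{var} $(3)$ and \eqref{key} with $j_0=1$, $\varphi=x$ and $\ell=0$. This gives $Z_n(x,z)\ge ce^{-zx^4/4}$ for constant fields $|x|\le1$. By \eqref{fubini}, $Z_0\ge cT^{-1/4}$ for $T\le1$. Hence $f=Z_J/Z_0$ satisfies \eqref{leading} with $r\ge1/4$, and
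\[
f(T)^T=e^{-\xi_0}\big(1+rT\log T+o(T\log T)\big).
\]
Any field which contains the functional integrals must therefore allow such logarithms.}
\end{rem}

\end{document}
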